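\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\ph{\varphi}
\def\tr{\mathrm{tr}}
\def\HS{\mathrm{HS}}
\def\bR{\mathbb{R}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\one{\mathbf{1}}
\def\tom{\widetilde{\omega}}
\def\trho{\widetilde{\rho}}

\title{Propagation of semiclassical commutator bounds \\ for Slater determinants with Coulomb interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Hartree-Fock equation for $N$ fermions with Coulomb or Newton interaction, in the joint mean field and semiclassical scaling $\eps=N^{-1/3}$. The initial datum is the Fermi sea of a trap. We prove that the commutators of the solution with position and momentum have trace norm of the optimal order $N\eps$ on every bounded time interval, with no cutoff and no smallness condition. On a time interval independent of $N$, we also prove that the densities of these commutators are of order $N\eps$ in every $L^r$ with $r<\infty$. This is the hypothesis under which Porta, Rademacher, Saffirio and Schlein derived the Hartree-Fock equation for Coulomb systems. It was known only for translation invariant states, which do not move.
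\end{abstract}

\section{Introduction}

A Slater determinant of $N$ fermions is described by an orthogonal projection $\omega_N$ of rank $N$ on $L^2(\bR^3)$. In the mean field regime, it evolves by the Hartree-Fock equation
\begin{equation}\label{eq:HF}
i\eps\partial_t\omega_{N,t}=\big[-\eps^2\Delta+V*\rho_t-X_t,\omega_{N,t}\big],\qquad \omega_{N,0}=\omega_N .
\end{equation}
Here $\eps=N^{-1/3}$, $\rho_t(x)=N^{-1}\omega_{N,t}(x;x)$ and $X_t(x;y)=N^{-1}V(x-y)\omega_{N,t}(x;y)$. The limit $N\to\infty$ is also a semiclassical limit. In it, $\omega_{N,t}$ turns into the characteristic function of a region of phase space, transported by the Vlasov flow. The boundary of this region is the Fermi surface.

The quantum analogue of a Fermi surface of finite area is the pair of bounds
\begin{equation}\label{eq:comm}
\tr\,|[x,\omega_{N,t}]|\le CN\eps,\qquad \tr\,|[\eps\nabla,\omega_{N,t}]|\le CN\eps .
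\end{equation}
Benedikter, Porta and Schlein \cite{BPS} based their derivation of (\ref{eq:HF}) from the many-body Schr\"odinger equation on these bounds. At time zero they are by now well understood. They were proven for spectral projections of Schr\"odinger operators in \cite{FM}; see \cite{CL} for non-smooth potentials and \cite{CLLS} for low temperature states. Their propagation in time was proven in \cite{BPS} for potentials with $\int(1+k^2)|\widehat V(k)|\,dk<\infty$.

For the Coulomb potential, propagation has remained open. Porta, Rademacher, Saffirio and Schlein \cite{PRSS} derived (\ref{eq:HF}) on a time interval $[0;T]$ under the hypothesis that, for some $r>5$,
\begin{equation}\label{eq:PRSS}
\sup_{t\in[0;T]}\sum_{i=1}^3\Big[\|\rho_{|[x_i,\omega_{N,t}]|}\|_{L^1}+\|\rho_{|[x_i,\omega_{N,t}]|}\|_{L^r}\Big]\le CN\eps ,
\end{equation}
where $\rho_A(x)=A(x;x)$. They checked (\ref{eq:PRSS}) for translation invariant states in a periodic box, and left open which other initial data satisfy it. Semiclassical regularity for singular interactions was later propagated for mixed states: locally in time for potentials up to the Coulomb one \cite{CLS}, and globally for $|x|^{-a}$ with $a<1/2$ \cite{CLS2}. The regularity assumed in those works is not available for projections \cite{La}.

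The aim of this paper is to prove (\ref{eq:comm}) for all times, and (\ref{eq:PRSS}) on a time interval of order one, for a gas released from a trap. Throughout, $V(x)=\pm1/|x|$, with either sign.

Let us describe the initial data. The trap is a potential $W\in C^\infty(\bR^3)$ with
\[
W(x)\ge c|x|^2-C,\qquad |\partial^\alpha W|\le C_\alpha\quad\text{for }|\alpha|\ge2 .
\]
We define the Fermi level $\mu$ by $(2\pi)^{-3}|\{(x,v):v^2+W(x)\le\mu\}|=1$, and we assume that $\nabla W\neq0$ on $\{W=\mu\}$. Let $\mu_N$ be the $N$-th eigenvalue of $H=-\eps^2\Delta+W$. We take any projection $\omega_N$ of rank $N$ with
\begin{equation}\label{eq:data}
\one(H<\mu_N)\le\omega_N\le\one(H\le\mu_N).
\end{equation}

\begin{theorem}\label{thm:trace}
Let $\omega_{N,t}$ solve (\ref{eq:HF}) with $V(x)=\pm1/|x|$ and initial data (\ref{eq:data}). For every $T>0$ there is $C>0$ such that, for all large $N$,
\[
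\sup_{|t|\le T}\sum_{i=1}^3\Big[\tr\,|[x_i,\omega_{N,t}]|+\tr\,|[\eps\partial_i,\omega_{N,t}]|\Big]\le CN\eps .
\]
\end{theorem}

\begin{theorem}\label{thm:dens}
In the same setting there is $T_0>0$, depending only on $W$, with the following property. For every $1\le r<\infty$ there is $C_r>0$ such that, for all large $N$,
\[
\sup_{t\in[0;T_0]}\sum_{i=1}^3\Big[\|\rho_{|[x_i,\omega_{N,t}]|}\|_{L^r}+\|\rho_{|[\eps\partial_i,\omega_{N,t}]|}\|_{L^r}\Big]\le C_rN\eps .
\]
In particular, (\ref{eq:PRSS}) holds with $T=T_0$.
\end{theorem}

The only other condition on $\omega_N$ in \cite[Theorem 1.1]{PRSS} is $\tr\,(-\eps^2\Delta)\omega_N\le CN$, which follows from (\ref{eq:data}). That theorem therefore gives the following statement.

\begin{corollary}
Let $V(x)=1/|x|$. Let $\psi_{N,t}$ be a normalized antisymmetric solution of
\[
i\eps\partial_t\psi_{N,t}=\Big[\sum_j-\eps^2\Delta_{x_j}+\frac1N\sum_{i<j}V(x_i-x_j)\Big]\psi_{N,t},
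\]
with one-particle reduced density $\gamma_{N,t}$, $\tr\,\gamma_{N,t}=N$. If $\tr\,|\gamma_{N,0}-\omega_N|\le CN^\alpha$ with $0\le\alpha<1$, then for every $\delta>0$
\[
\sup_{t\in[0;T_0]}\tr\,|\gamma_{N,t}-\omega_{N,t}|\le C_\delta\big[N^\alpha+N^{11/12+\delta}\big].
\]
\end{corollary}

The order $N\eps$ in Theorem \ref{thm:trace} is optimal. With $p=-i\eps\nabla$, every projection $\omega$ of rank $N$ with smooth and decaying orbitals satisfies $\tr\,\omega[[x_1,\omega],[p_1,\omega]]=-iN\eps$. Since $\|[x_1,\omega_{N,t}]\|$ and $\|[p_1,\omega_{N,t}]\|$ stay bounded (Proposition \ref{prop:apriori}), both trace norms are at least $cN\eps$.

Theorem \ref{thm:dens} is a short time statement. Thus the $L^1$ part of (\ref{eq:PRSS}) is settled for all times, and the $L^r$ part only up to $T_0$. The proof uses that the velocity sections of the Fermi sea are uniformly convex, and convexity may be lost later. We do not know whether the $L^r$ bounds survive this. Theorem \ref{thm:trace} needs no information on the shape of the Fermi surface at time $t$.

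Let us explain the idea of the proof. A bounded density produces a force that is only log-Lipschitz, so the Gronwall argument of \cite{BPS} loses a factor $e^{C\sqrt{\log N}}$. Instead, we evolve the observables $x$ and $p$ backwards and commute them with the initial projection. We show that such a commutator has trace norm $O(N\eps)$ as soon as the observable has slightly more than $3/2$ derivatives in the Hilbert-Schmidt sense. A projection has almost $1/2$ derivative in this sense, so the force and the flow have almost $3/2$, which just fails. Velocity averaging gives the density an extra $1/4$ derivative, and this margin absorbs all logarithmic losses. For Theorem \ref{thm:dens}, we view $\omega_{N,t}$ as a spectral projection of the transported Hamiltonian, and we bound the density of its energy shells by a positive commutator.

Several ingredients have well known models. The static estimate is inspired by Peller's description of trace class Hankel operators \cite{Pe}. The averaging argument is that of DiPerna and Lions \cite{DL}. Transport estimates with a small loss of regularity go back to Bahouri and Chemin \cite{BC}, and the rescaling that turns $\log$ into $\sqrt{\log}$ is used in \cite{LaP}. The level set point of view comes from vortex patches \cite{BeC}, and the positive commutator method from Putnam and Kato \cite{K}.

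\section{Phase Space Representation}

From now on $N$ is large, and constants may depend on $W$ and $T$ but not on $N$. We set
\[
p=-i\eps\nabla,\qquad z=(x,p),\qquad \Lambda=1+x^2+p^2,\qquad m=(1+p^2)^{-1}.
\]
Derivatives and translations of an operator $B$ in phase space are defined by
\[
D_jB=\eps^{-1}[z_j,B],\qquad \tau_\zeta B=e^{i\zeta\cdot z/\eps}Be^{-i\zeta\cdot z/\eps},\qquad\zeta\in\bR^6 .
\]
The $D_j$ commute with each other, and $\partial_{\zeta_j}\tau_\zeta B=i\tau_\zeta D_jB$. We write $D_x$ for the commutators with $x$, and $D_p$ for those with $p$. A norm of $DB$ or $D^2B$ means the sum over all components. Besides the operator norm $\|B\|$, we use
\begin{align*}
\|B\|_2&=\eps^{3/2}\|B\|_\HS, & \|B\|_{m,\infty}&=\|B\|+\|mBm^{-1}\|,\\
\|B\|_{m,2}&=\|mB\|_2, & \|B\|_{\Lambda,2}&=\|\Lambda^{-4}B\|_2\le C\|B\|_{m,2}.
\end{align*}

We need some standard facts from semiclassical calculus \cite[Chapters 7--9]{DS}. For every integer $k\ge0$, the norms $\|\Lambda^k\psi\|$, $\|\langle H\rangle^k\psi\|$ and $\sum_{|\alpha|\le2k}\|z^\alpha\psi\|$ are equivalent, uniformly in $\eps$. For $\eta\in C_c^\infty(\bR)$, the Weyl symbol of $\eta(H)$ is $\eta(v^2+W(x))+O(\eps)$ in $\cS(\bR^6)$. It follows that $\mu_N\to\mu$, that $\|\Lambda^k\omega_N\|\le C_k$, and that
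\begin{equation}\label{eq:diag}
\Lambda^{-4}(x;x)\le CN\langle x\rangle^{-4}.
\end{equation}
Moreover, the Wigner function of $\omega_N$ tends weakly to $f_0=(2\pi)^{-3}\one(v^2+W\le\mu)$. Our convention for the Wigner function of $\omega$ is
\[
f(x,v)=\Big(\frac{\eps}{2\pi}\Big)^3\int\omega\Big(x+\frac{\eps y}2;x-\frac{\eps y}2\Big)e^{-iv\cdot y}\,dy ,
\]
so that $\int f\,dv=N^{-1}\omega(x;x)$ and $\|f\|_{L^2}=(2\pi)^{-3/2}\|\omega\|_2$.

Fix $0<c_0\le1/8$ such that $\nabla W\ne0$ on $\{|W-\mu|\le4c_0\}$. Fix a smooth nondecreasing $F$ with $F(\lambda)=\lambda$ for $\lambda\le\mu+2$, and $F$ constant for $\lambda\geq\mu+3$. Put $G_0=F(H)$. Up to a constant, $G_0$ has a symbol bounded in $\cS$. Writing it as a superposition of the operators $e^{i\zeta\cdot z}$, we find
\begin{equation}\label{eq:G0}
\|[G_0,B]\|\le C\eps\|DB\|,\qquad\|[G_0,B]\|_{\Lambda,2}\le C\eps\|DB\|_{\Lambda,2}.
\end{equation}
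The same holds with $G_0$ replaced by $D^\alpha G_0$. We will also use that, for bounded self-adjoint $A\ge a+d$ and $A'\le a$,
\begin{equation}\label{eq:syl}
\|B\|\le d^{-1}\|AB-BA'\|
\end{equation}
in the operator and in the Hilbert-Schmidt norm. This follows from the formula $B=\int_0^\infty e^{-sA}(AB-BA')e^{sA'}ds$.

Next, we decompose the mean field $\Phi_t=V*\rho_t$ into frequencies. Let $\chi$ be smooth and radial, equal to one for $|k|\le1$ and to zero for $|k|\ge2$. For dyadic $q\geq 1$ and a function $a$, set $a^{\le q}=\chi(-i\nabla/q)a$. Set $a^1=a^{\le1}$, and $a^q=a^{\le q}-a^{\le q/2}$ for $q\ge2$. Let $Q$ be the dyadic number in $[1/\eps;2/\eps)$. For $q\le Q$, let $U_q(t,s)$ be the propagator of
\[
i\eps\partial_t\psi=h_q(t)\psi,\qquad h_q(t)=p^2+\Phi_t^{\le q}.
\]
We write $U=U_Q(t,0)$ and $\tom_t=U\omega_NU^*$, with density $\trho_t(x)=N^{-1}\tom_t(x;x)$. Our first proposition shows that $\tom_t$ can replace $\omega_{N,t}$.

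\begin{proposition}\label{prop:apriori}
For every $T>0$ and every integer $k\geq0$ there is $C>0$ such that, for $|t|,|s|\le T$ and $q\le Q$,
\begin{align}
\|\Lambda^k\omega_{N,t}\|+\|\Lambda^kU_q(t,s)\Lambda^{-k}\|+\|m^{-1}U_q(t,s)m\|&\le C,\label{eq:mom}\\
\|\Lambda^k(\omega_{N,t}-\tom_t)\Lambda^k\|&\le C\eps .\label{eq:diff}
\end{align}
\end{proposition}

With (\ref{eq:diag}), we deduce that
\begin{equation}\label{eq:rho}
\rho_t(x)\le C\langle x\rangle^{-4},\qquad|\rho_t(x)-\trho_t(x)|\le C\eps\langle x\rangle^{-4}.
\end{equation}
Hence, for $r\in\{2,\infty\}$,
\begin{equation}\label{eq:Phi}
\|\partial^\alpha\Phi^q\|_{L^r}\le C_\alpha q^{|\alpha|-2}\|\rho^q\|_{L^r}\ \ (q\ge2),\qquad\|\partial^\alpha\Phi^1\|_{L^r}\le C_\alpha\ \ (\alpha\neq0).
\end{equation}

In the next two lemmas, $\|\cdot\|_*$ is any of the norms $\|\cdot\|$, $\|\cdot\|_2$, $\|\cdot\|_{m,\infty}$, $\|\cdot\|_{m,2}$.

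\begin{lemma}\label{lm:bern}
Let $1\le q\le Q$, and let $\widehat a$ be supported in $|k|\le2q$. Then
\[
\|[a(x),B]\|_*\le C\eps q\|a\|_{L^\infty}\|D_xB\|_*,\qquad\|[a(x),B]\|_{m,2}\le C\eps q\|a\|_{L^2}\|D_xB\|_{m,\infty}.
\]
\end{lemma}

\begin{lemma}\label{lm:gron}
Let $q\le Q$ and $B(t)=U_q(t,s)BU_q(t,s)^*$. Let $L$ be the supremum of $1+\sum_{2\le q'\le q}\|\rho^{q'}\|_{L^\infty}$ over the times between $s$ and $t$. Then, with $\Gamma=C\min\{e^{CL|t-s|},e^{C\sqrt L}\}$,
\begin{align*}
\|DB(t)\|_*&\le\Gamma\|DB\|_*,\\
\|D^2B(t)\|_*&\le\Gamma\|D^2B\|_*+\Gamma\Big|\int_s^t\eps^{-1}\|[\nabla^2\Phi_{t'}^{\le q},B(t')]\|_*\,dt'\Big| .
\end{align*}
By (\ref{eq:rho}) we have $L\le C\log(2q)$, and therefore $\Gamma\le C_\delta q^\delta$ for every $\delta>0$.
\end{lemma}

Theorem \ref{thm:trace} is a consequence of two estimates, which are proven in the next section. The first concerns only the initial data.

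\begin{proposition}\label{prop:static}
Let $B$ be symmetric and $q\ge1$. If $\|B\|_{\Lambda,2}\le\beta$ and $\|D^2B\|_{\Lambda,2}\le q^2\beta$, then
\[
\tr\,|[B,\omega_N]|\le CN\eps\,q^{3/2}\beta .
\]
\end{proposition}

\begin{proposition}\label{prop:aver}
For every $T,\delta>0$ there is $C>0$ such that, for $2\le q\le Q$,
\[
\int_{-T}^T\|\rho_t^q\|_{L^2}\,dt\le Cq^{-3/4+\delta}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
The operator $\omega_{N,t}-\tom_t$ has rank at most $2N$. By (\ref{eq:diff}), its commutator with $z_j$ has trace norm at most $CN\eps$. It is therefore enough to bound
\[
\tr\,|[z_j,\tom_t]|=\tr\,|[B_Q(0),\omega_N]|,\qquad\text{where }B_q(s)=U_q(s,t)z_jU_q(s,t)^* .
\]
Below, $\delta>0$ is arbitrarily small and may change from line to line. Since $Dz_j$ is constant, Lemma \ref{lm:gron} gives $\|DB_q(s)\|_{m,\infty}\le Cq^\delta$. Since $D^2z_j=0$, the same lemma, the second bound of Lemma \ref{lm:bern}, (\ref{eq:Phi}) and Proposition \ref{prop:aver} give
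\[
\|D^2B_q(0)\|_{m,2}\le Cq^\delta\Big(1+\sum_{2\le q'\le q}q'\int_{-T}^T\|\rho_s^{q'}\|_{L^2}\,ds\Big)\le Cq^{1/4+\delta}.
\]
For $q\ge2$, Duhamel's formula reads
\[
Z_q:=B_q(0)-B_{q/2}(0)=\frac i\eps\int_0^tU_q(0,s)\,[\Phi_s^q,B_{q/2}(s)]\,U_q(0,s)^*\,ds .
\]
By (\ref{eq:mom}) and the same bounds as before,
\[
\|Z_q\|_{m,2}\le Cq^{-1+\delta}\int_{-T}^T\|\rho_s^q\|_{L^2}\,ds\le Cq^{-7/4+\delta}.
\]
Proposition \ref{prop:static}, with $\beta=Cq^{-7/4+\delta}$, now yields
\[
\tr\,|[Z_q,\omega_N]|\le CN\eps\,q^{-1/4+\delta}.
\]
This is summable over dyadic $q$. Finally, $\|B_1(0)\|_{\Lambda,2}\le C$ by (\ref{eq:mom}) and (\ref{eq:diag}). So Proposition \ref{prop:static} applies to $B_1(0)$ with $q=1$. Since $B_Q(0)=B_1(0)+\sum_{2\le q\le Q}Z_q$, the theorem follows.
\end{proof}

We conclude this section with the proofs of Proposition \ref{prop:apriori} and of the two lemmas.

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
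For fixed $N$, the equation (\ref{eq:HF}) is globally well posed (see \cite{BDF}; the sign of $V$ plays no role). The domain of $\Lambda^k$ is preserved as long as $M(t)=\|\Lambda^k\omega_{N,t}\|$ stays bounded. We may assume $k\ge2$. Write the Hartree-Fock Hamiltonian as $h_Q+R$, with $R=\Phi-\Phi^{\le Q}-X$. We claim that
\begin{equation}\label{eq:R}
\|R\|+\|\Lambda^kR\Lambda^{-k}\|\le C\eps^2M^2 .
\end{equation}

Let $q>Q$ and $\Pi=\one(|p|\le\eps q/5)$. The density of $\Pi\omega_{N,t}\Pi$ does not contribute to $\rho^q$. We have $\|\omega_{N,t}\delta_x\|\le CM\sqrt N$ and $\|\omega_{N,t}(1-\Pi)\delta_x\|\le CM\sqrt N(\eps q)^{3/2-2k}$. Hence $\|\rho^q\|_{L^\infty}\le CM^2(\eps q)^{3/2-2k}$. Summing over $q>Q$, we get
\[
\|(\eps\partial)^\alpha(\Phi-\Phi^{\le Q})\|_{L^\infty}\le C\eps^2M^2\qquad(|\alpha|\le2k).
\]
This proves (\ref{eq:R}) for the potential part of $R$.

For the exchange part, let $X_A$ have the kernel $N^{-1}V(x-y)A(x;y)$. Split $V=V_<+V_>$ at the frequency $1/\eps$, so that $\|\widehat V_<\|_{L^1}\le C/\eps$ and $\|V_>\|_{L^2}\le C\eps^{1/2}$. The contribution of $V_<$ to $\|X_A\|$ is at most $C\eps^2\|A\|$. By Cauchy-Schwarz, that of $V_>$ is at most
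\[
N^{-1}\|V_>\|_{L^2}\sup_x\|A(x;\cdot)\|_{L^2}\le C\eps^2\|m^{-1}A\| .
\]
Taking adjoints as well, we obtain $\|X_A\|\le C\eps^2\min\{\|m^{-1}A\|,\|Am^{-1}\|\}$. Now $[z_j,X_A]=X_{[z_j,A]}$. So for $|\alpha|\le2k$, the operator $z^\alpha X$ is a sum of terms $X_Az^\gamma$ with $|\gamma|\le 2k$, $A=z^{\beta}\omega_{N,t}z^{\beta'}$ and $|\beta|+|\beta'|\le2k$. One of $|\beta|,|\beta'|$ is at most $2k-2$, and $\omega_{N,t}=\omega_{N,t}^2$. Hence $\|X_A\|\le C\eps^2M^2$, and (\ref{eq:R}) follows.

By Bernstein's inequality, for $q\le Q$,
\[
\|[\Lambda^k,h_q]\Lambda^{-k}\|+\|[m^{-1},h_q]m\|\le C\eps(1+\|\nabla\Phi\|_{L^\infty}).
\]
Consider a time interval around zero on which $\|\nabla\Phi_t\|_{L^\infty}\le E$. Gronwall's lemma gives the bounds on $U_q$ in (\ref{eq:mom}). For the Hartree-Fock propagator $\cU$, it gives
\[
\|\Lambda^k\cU(t,s)\Lambda^{-k}\|\le\exp\Big(C\Big|\int_s^t(1+E+\eps M^2)\Big|\Big).
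\]
By continuity, $M\le C$ for large $N$. Duhamel's formula and (\ref{eq:R}) then give $\|\Lambda^k(\cU-U_Q)\Lambda^{-k}\|\le C\eps$, which implies (\ref{eq:diff}).

It remains to bound the force on $[-T;T]$. The Vlasov-Poisson equation
\[
\partial_tf+2v\cdot\nabla_xf-\nabla(V*\rho_f)\cdot\nabla_vf=0,\qquad\rho_f=\int f\,dv,
\]
with the bounded and compactly supported datum $f_0$, has a global weak solution with $\rho_f\in L^\infty([-T;T]\times\bR^3)$ \cite{LPe}. It is the only weak solution with bounded density \cite{Lo}. Let $E=1+\sup_{|t|\le T}\|\nabla V*\rho_{f_t}\|_{L^\infty}$. Let $T_N\le T$ be the largest time such that $\|\nabla\Phi_t\|_{L^\infty}\le E$ for $|t|\le T_N$. At $t=0$ this inequality holds for large $N$, by weak convergence of the initial data and (\ref{eq:diag}).

On $[-T_N;T_N]$ we have the bounds proven above. So the Wigner functions of $\omega_{N,t}$ are bounded in $L^2$ with all velocity weights, they are equicontinuous in time as distributions, and $\rho_t\le C\langle x\rangle^{-4}$. Every subsequence thus has a further subsequence along which they converge weakly, and $\nabla\Phi$ converges uniformly in $(t,x)$. The contribution of $R$ to the Wigner equation is $O(\eps)$ in $L^2$. As in \cite{LP}, the limit is a weak solution of the Vlasov-Poisson equation. Its density is bounded, so it equals $f$. Hence $\|\nabla\Phi_t\|_{L^\infty}\le E-1+o(1)$ for $|t|\le T_N$, and $T_N=T$ for large $N$.
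\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:bern}]
Put $u=x-y$ and $\kappa_j(u)=(1-\chi(u))u_j/|u|^2$. Since $a$ is entire,
\[
a(x)-a(y)=-\sum_{\alpha\neq0}\frac{\partial^\alpha a(x)}{\alpha!}(-u)^\alpha\chi(qu)+q\,(a(x)-a(y))\sum_{j=1}^3u_j\kappa_j(qu).
\]
We multiply by $B(x;y)$ and use one factor $u_j$ in each term to form $[x_j,B]$. This writes $[a,B]$ as a sum of terms $b(x)S_\ph([x_j,B])$, and of terms $S_\ph([x_j,B])\,b(x)$ with $b=-qa$. Here $S_\ph$ multiplies a kernel by $\ph(qu)$, so it is a superposition of conjugations by $e^{iqk\cdot x}$ with weight $\widehat\ph(k)$. Since $\eps q\le2$, its norm with respect to $\|\cdot\|_*$ is at most $C\int\langle k\rangle^4|\widehat\ph(k)|\,dk$.

This integral is finite for $\ph=\kappa_j$, because $\widehat\kappa_j$ decays rapidly and is $O(|k|^{-2})$ at zero. For $\ph=u^\beta\chi$ it is at most $C^{1+|\beta|}$. Bernstein's inequality gives $\|\partial^\alpha a\|_{L^r}\le(Cq)^{|\alpha|}\|a\|_{L^r}$. So the sum over all terms of $\|b\|_{L^r}$ times the norm of $S_\ph$ is at most $Cq\|a\|_{L^r}$.

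The first claim now follows from $\|mbm^{-1}\|\le C\|b\|_{L^\infty}$. The second follows from $\|mb\|_2=C\|b\|_{L^2}$, which gives $\|bA\|_{m,2}+\|Ab\|_{m,2}\le C\|b\|_{L^2}\|A\|_{m,\infty}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:gron}]
The potential $\Phi^{\le q}$ is smooth and bounded, and its gradient lies in all Sobolev spaces. So, for fixed $N$, the following identities hold on Schwartz functions, and the resulting integral equations can be solved by iteration in each of our norms. With $\mathcal L=-i\eps^{-1}[h_q,\cdot\,]$,
\[
(\partial_t-\mathcal L)D_xB=2D_pB,\qquad(\partial_t-\mathcal L)D_pB=-\eps^{-1}[\nabla\Phi^{\le q},B].
\]
By Lemma \ref{lm:bern} and (\ref{eq:Phi}), the last term is bounded by $CL\|D_xB\|_*$. By (\ref{eq:mom}), the flow of $\mathcal L$ is bounded in $\|\cdot\|_*$. Gronwall's lemma, applied to $\|DB\|_*$ and to $\sqrt L\|D_xB\|_*+\|D_pB\|_*$, gives the two choices of $\Gamma$.

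If we differentiate once more, the only new term is the source $\eps^{-1}[\nabla^2\Phi^{\le q},B]$ in the equation for $D_p^2B$. We conclude in the same way, using now the quantity $L\|D_x^2B\|_*+\sqrt L\|D_xD_pB\|_*+\|D_p^2B\|_*$.
\end{proof}

\section{Control of the Trace Norm}

In this section we prove Propositions \ref{prop:static} and \ref{prop:aver}. We need the following bound on spectral projections. It will be used again in Section \ref{sec:dens}, and its proof is given at the end of this section.

\begin{lemma}\label{lm:pos}
Let $G$ be a bounded self-adjoint operator on a Hilbert space, and let $A_1,\dots,A_n$ be self-adjoint, $n\le6$. Suppose that $i\eps^{-1}[G,A_j]=B_j+B_j'$ with bounded $B_j,B_j'$. Let $\eps^{1/2}\le\kappa\le1$, and let $Y_j$ be bounded operators. Assume that
\begin{gather*}
\|G\|\le C_0,\qquad\|[G,B_j]\|\le C_0\eps,\qquad\|B_j'\|\le\kappa|\log\eps|^{-2},\\
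\|Y_j\|\le C_0\kappa^{-1},\qquad\|[G,Y_j]\|+\|[A_j,Y_j]\|\le C_0\eps\kappa^{-2}.
\end{gather*}
Then, for small $\eps$, all $\nu\in\bR$ and all $\psi$ in the domains of the $A_j$,
\[
\|\one(|G-\nu|\le\eps/\kappa)\psi\|^2\le\frac C{\kappa^2}\|\psi\|\Big(\sum_j\|A_j\psi\|+\frac\eps\kappa\|\psi\|\Big)+C\Big\|\Big(1-\sum_jB_jY_j\Big)\psi\Big\|^2 ,
\]
where $C$ depends only on $C_0$.
\end{lemma}

Fix a real, even $\phi\in\cS(\bR^6)$ with $\int\phi=1$. We smooth operators at the scale $1/\lambda$ by
\[
B^{[\lambda]}=\int\lambda^6\phi(\lambda\zeta)\,\tau_\zeta B\,d\zeta .
\]

\begin{proof}[Proof of Proposition \ref{prop:static}]
We first prove a trace inequality on energy shells. Let $P_u=\one(|H-\mu_N|\le u)$. We claim that, for $\eps\le u\le C$ and every operator $A$,
\begin{equation}\label{eq:shell}
\|P_uA\|_\HS^2\le CNu\,\|A\|_{\Lambda,2}\big(\|A\|_{\Lambda,2}+\|DA\|_{\Lambda,2}\big).
\end{equation}
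For $u\ge c_0/4$ this is clear, since $\|P_u\Lambda^4\|\le C$. For smaller $u$, we apply Lemma \ref{lm:pos} with $\kappa=1$ in the space of Hilbert-Schmidt operators. We take $A_j=[z_j,\cdot\,]$, and we let $G=G_0$, $B_j=i\eps^{-1}[G_0,z_j]$ and $Y_j$ act by left multiplication; $B_j'=0$.

Choose $\eta\in C_c^\infty((\mu-3c_0;\mu+3c_0))$ equal to one on $[\mu-2c_0;\mu+2c_0]$. The principal symbols $b_j$ of the $B_j$ have no common zero on the support of $\eta(v^2+W)$. So there are $y_j\in C_c^\infty(\bR^6)$ with $\sum b_jy_j=1$ on this support. Let $Y_j$ be their Weyl quantizations. Then $(1-\sum B_jY_j)\eta(H)$ has a symbol of order $\eps$ in $\cS$. With $\psi=\eta(H)A$, the lemma gives
\[
\|\one(|H-\nu|\le\eps)A\|_\HS^2\le CN\eps\,\|A\|_{\Lambda,2}\big(\|A\|_{\Lambda,2}+\|DA\|_{\Lambda,2}\big)\qquad(|\nu-\mu|\le c_0).
\]
Summing over $O(u/\eps)$ windows proves (\ref{eq:shell}). The choice $A=1$ gives
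\begin{equation}\label{eq:weyl}
\tr\,\one(|H-\nu|\le\eps)\le CN\eps\quad(|\nu-\mu|\le c_0),\qquad\tr\,P_u\le CNu .
\end{equation}

Next, we show that if $\lambda\geq1$ and $\|D^lB\|_{\Lambda,2}\le\lambda^l\beta$ for $0\le l\le3$, then
\begin{equation}\label{eq:onescale}
\tr\,|\omega_NB(1-\omega_N)|\le CN\eps\lambda^{3/2}\beta .
\end{equation}
If $\eps\lambda\ge1$, it is enough to use $\tr\,|\omega_NB|\le\sqrt N\|\omega_NB\|_\HS\le CN\beta$. Otherwise, we decompose
\[
\omega_N=\omega_NP_{\eps\lambda}+\sum_uP_u^-,\qquad P_u^-=\one(u<\mu_N-H\le2u),
\]
where $u=2^n\eps\lambda$, $n\geq0$, and $u\le C$. By Cauchy-Schwarz, (\ref{eq:shell}) and (\ref{eq:weyl}),
\[
\tr\,|P_{\eps\lambda}B|\le C(N\eps\lambda)^{1/2}(N\eps\lambda^2)^{1/2}\beta=CN\eps\lambda^{3/2}\beta .
\]
For the other terms, set $A=[G_0,[G_0,B]]$. By (\ref{eq:G0}), $\|A\|_{\Lambda,2}\le C\eps^2\lambda^2\beta$ and $\|DA\|_{\Lambda,2}\le C\eps^2\lambda^3\beta$. We have $G_0\ge\mu_N$ on the range of $1-\omega_N$, and $G_0\le\mu_N-u$ on the range of $P_u^-$. Applying (\ref{eq:syl}) twice, and then (\ref{eq:shell}), we find
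\[
\tr\,|P_u^-B(1-\omega_N)|\le C(Nu)^{1/2}u^{-2}\|P_{2u}A\|_\HS\le CN\eps^2\lambda^{5/2}u^{-1}\beta .
\]
The sum over $u$ gives (\ref{eq:onescale}).

Finally, let $B$ be as in the proposition, and write
\[
B=B^{[q]}+\sum_{\lambda=2q,4q,\dots}\big(B^{[\lambda]}-B^{[\lambda/2]}\big).
\]
We have $\|\tau_\zeta A\|_{\Lambda,2}\le C\langle\zeta\rangle^8\|A\|_{\Lambda,2}$. Letting the derivatives fall on $\phi$, we get $\|D^lB^{[q]}\|_{\Lambda,2}\le Cq^l\beta$. The kernel defining $B^{[\lambda]}-B^{[\lambda/2]}$ and all its derivatives have vanishing moments of order zero and one. So Taylor's formula gives
\[
\|D^l(B^{[\lambda]}-B^{[\lambda/2]})\|_{\Lambda,2}\le C\lambda^{l-2}q^2\beta .
\]
We apply (\ref{eq:onescale}) to each term. Since $\sum_\lambda\lambda^{-1/2}q^2\le Cq^{3/2}$ and $\tr\,|[B,\omega_N]|\le2\,\tr\,|\omega_NB(1-\omega_N)|$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:aver}]
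We work on the time interval $[-T-1;T+1]$. We first show that $\tom_t$ has almost half a derivative.

Proposition \ref{prop:static} with $B=z_j$ gives $\tr\,|D_j\omega_N|\le CN$. Hence $\tr\,|\tau_\zeta\omega_N-\omega_N|\le CN|\zeta|$, and $\|\tau_\zeta\omega_N-\omega_N\|_2\le C|\zeta|^{1/2}$. It follows that
\[
\|\omega_N-\omega_N^{[\lambda]}\|_2\le C\lambda^{-1/2},\qquad\|D\omega_N^{[\lambda]}\|_2\le C\lambda^{1/2}.
\]
For dyadic $\lambda$, let $q=\min\{\lambda,Q\}$ and $\gamma_t=U_q(t,0)\omega_N^{[\lambda]}U_q(t,0)^*$. Lemma \ref{lm:gron} gives $\|D\gamma_t\|_2\le C\lambda^{1/2+\delta}$. By Duhamel's formula, Lemma \ref{lm:bern} and (\ref{eq:Phi}),
\[
\|\tom_t-\gamma_t\|_2\le C\lambda^{-1/2}+C\sum_{\lambda<q'\le Q}\frac1{q'}\sup_s\|D\gamma_s\|_2\le C\lambda^{-1/2+\delta}.
\]
Choosing $\lambda\simeq1/|\zeta|$, we obtain $\|\tau_\zeta\tom_t-\tom_t\|_2\le C|\zeta|^{1/2-\delta}$. So the Wigner function $f$ of $\tom_t$ is bounded in $L^2_vH^s_x$ for every $s<1/2$.

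This function solves
\[
\partial_tf+2v\cdot\nabla_xf=\nabla_v\cdot J,\qquad\check J(x,y)=\check f(x,y)\int_{-1/2}^{1/2}\nabla\Phi^{\le Q}(x+\theta\eps y)\,d\theta ,
\]
where $\check{\ }$ is the inverse Fourier transform in $v$. By (\ref{eq:Phi}), $\nabla\Phi^{\le Q}$ is bounded in $C^{3/4}$. Hence $J$ is also bounded in $L^2_vH_x^s$.

We multiply $f$ by a cutoff in time, equal to one on $[-T;T]$, and we take the Fourier transform in $(t,x)$, with dual variables $(\sigma,\xi)$. This gives
\[
i\ell\,\widehat f=\nabla_v\cdot\widehat J+\widehat J_0,\qquad\ell=\sigma+2v\cdot\xi ,
\]
where the localized $f$, $J$ and the new term $J_0$ are bounded in $L^2_{t,v}H^s_x$. For $|\xi|\simeq q$ and $b\ge1$, put
\[
n_1(v)=\chi(v/b)\,\chi(\ell/\sqrt q),\qquad n_2(v)=\chi(v/b)\,\frac{1-\chi(\ell/\sqrt q)}{i\ell}.
\]
Then
\[
\int\chi(v/b)\widehat f\,dv=\int\big(n_1\widehat f+n_2\widehat J_0-\nabla n_2\cdot\widehat J\big)\,dv .
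\]
Integrating first along the direction of $\xi$, we find $\|n_1\|_{L^2}+\|n_2\|_{H^1}\le Cb\,q^{-1/4}$. So the velocities $|v|\lesssim b$ contribute at most $Cb\,q^{-1/4-s}$ to the norm of $\trho^{\,q}$ in $L^2([-T;T]\times\bR^3)$.

By (\ref{eq:mom}), $\|\langle v\rangle^kf\|_{L^2}\le C_k$ for all $k$. So the remaining velocities contribute at most $C_kb^{3/2-k}$. We choose $b=q^\delta$ and $k$ large. Since $\|\rho_t-\trho_t\|_{L^2}\le C\eps\le C/q$ by (\ref{eq:rho}), the proposition follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:pos}]
Let $u=K\eps/\kappa$, with $K\geq1$ to be chosen. Put $a=(G-\nu)/u$ and $R_s=(a+is)^{-1}$ for $|s|\ge1$. Define
\[
S(\psi)=\sup_{\nu\in\bR}\|R_1\psi\|,\qquad S=S(\psi).
\]
Dividing the spectrum of $a$ into unit intervals, we find
\begin{equation}\label{eq:S}
\|R_s\psi\|\le CS|s|^{-1/2},\qquad\|\psi\|^2\le CS^2/u .
\end{equation}
From $R_1Y_j=Y_jR_1-R_1[a,Y_j]R_1$ we get $S(Y_j\psi)\le CS/\kappa$.

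We have $\arctan a=\frac12\int_{|s|\ge1}R_s\,ds$, with symmetric integration, and $(1+a^2)^{-1}=-\frac12\int_{|s|\ge1}R_s^2\,ds$. Together with $R_sB_jR_s=R_s^2B_j+R_s^2[a,B_j]R_s$, this gives
\[
(1+a^2)^{-1}B_j=\frac{iu}\eps[\arctan a,A_j]+\frac12\int_{|s|\ge1}\big(R_s^2[a,B_j]R_s+R_sB_j'R_s\big)\,ds .
\]
We take the matrix element between $\psi$ and $Y_j\psi$. The first term is bounded by
\[
\frac{Cu}\eps\big(\|\psi\|\|A_jY_j\psi\|+\|A_j\psi\|\|Y_j\psi\|\big)\le\frac{CK}{\kappa^2}\|\psi\|\Big(\|A_j\psi\|+\frac\eps\kappa\|\psi\|\Big).
\]
Since $\|[a,B_j]\|\le C_0\kappa/K$, the second is bounded by $CS^2/K$, by (\ref{eq:S}). The third is bounded by
\[
C\frac{\|B_j'\|}{\kappa}S^2\int_1^\infty\min\Big\{\frac1s,\frac1{us^2}\Big\}\,ds\le\frac{CS^2}{|\log\eps|}.
\]
Let $\psi_0=(1-\sum B_jY_j)\psi$. Then
\[
\|R_1\psi\|^2=\sum_j\langle\psi,(1+a^2)^{-1}B_jY_j\psi\rangle+\langle\psi,(1+a^2)^{-1}\psi_0\rangle ,
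\]
and the last term is at most $S\|\psi_0\|$. We take the supremum over $\nu$. For $K$ large and $\eps$ small, the terms proportional to $S^2$ can be absorbed on the left. The resulting bound on $S^2$ implies the lemma.
\end{proof}

\section{Control of the Densities}\label{sec:dens}

In this section we prove Theorem \ref{thm:dens}, by a continuity argument. We use Proposition \ref{prop:apriori} with $T=1$. Let $q_0$ be the largest dyadic number not exceeding $\eps^{-2/5}$. We assume that, on an interval $[0;t_1]$ with $t_1\le T_0\le1$,
\begin{equation}\label{eq:boot}
\|\rho^q\|_{L^\infty}\le Kq^{-5/4}\ \ (2\le q\le q_0),\qquad\|\rho^q\|_{L^\infty}\le|\log\eps|^3q^{-1}\ \ (q_0<q\le Q).
\end{equation}
Here $K\ge1$ is chosen at the end, and $T_0$ is then chosen so that $KT_0$ is small. No constant $C$ below depends on $K$. If $t_1=0$, the argument does not use (\ref{eq:boot}).

For $t\le t_1$, we define
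\[
H_t=UHU^*,\qquad G=UG_0U^*=F(H_t),\qquad G'=U_{q_0}(t,0)G_0U_{q_0}(t,0)^* .
\]
Then $\one(H_t<\mu_N)\le\tom_t\le\one(H_t\le\mu_N)$. By (\ref{eq:mom}), $\|\langle H_t\rangle^k\psi\|\simeq\|\Lambda^k\psi\|$.

Under (\ref{eq:boot}), Lemma \ref{lm:gron} holds with $L\le CK$, and therefore with $\Gamma\le C$. Moreover, $\sum_{2\le q\le q_0}q\|\rho^q\|_{L^\infty}\le CK$. With Lemma \ref{lm:bern} and (\ref{eq:G0}), we obtain
\begin{equation}\label{eq:Greg}
\|DG\|+\|DG'\|+\|D^2G'\|\le C,\qquad\|[G,B]\|\le C\eps\|DB\|\quad\text{for all }B .
\end{equation}
For the last bound we wrote $[G,B]=U[G_0,U^*BU]U^*$. By Duhamel's formula, $G-G'$ is the time integral of the evolved sources $-i\eps^{-1}[\Phi^q,G']$, $q_0<q\le Q$. Each source has norm at most $Cq^{-1}\|\rho^q\|_{L^\infty}$, and its derivative $D$ has norm at most $C\|\rho^q\|_{L^\infty}$. Hence, for large $N$,
\begin{equation}\label{eq:Gdiff}
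\|G-G'\|\le\eps^{1/2},\qquad\|D(G-G')\|\le\eps^{3/8}.
\end{equation}

We compare operators with functions by means of coherent states. For $\zeta=(x,v)$, let $e_\zeta(y)=(\pi\eps)^{-3/4}e^{iv\cdot y/\eps-|y-x|^2/2\eps}$. The map $(\cT\psi)(\zeta)=(2\pi\eps)^{-3/2}\langle e_\zeta,\psi\rangle$ is an isometry into $L^2(\bR^6)$. We call $b(\zeta)=\langle e_\zeta,Be_\zeta\rangle$ the lower symbol of $B$. Its derivatives are the lower symbols of the $D_jB$, up to order and factors $\pm i$. We have
\begin{equation}\label{eq:inter}
\|\cT B-b\cT\|\le C\sqrt\eps\,\|DB\| .
\end{equation}
Indeed, $\cT^*b\cT$ is the average of $\tau_\zeta B$ against a Gaussian of width $\sqrt\eps$, so it differs from $B$ by at most $C\sqrt\eps\|DB\|$. Furthermore $\cT\cT^*b\cT-b\cT=[\cT\cT^*,b]\cT$, and Schur's test applies to the Gaussian kernel of $\cT\cT^*$.

Let $g$ be the lower symbol of $G'$. By (\ref{eq:Gdiff}), $\|\cT G-g\cT\|\le C\sqrt\eps$. The equations in the proof of Lemma \ref{lm:gron} show that, for $|\alpha|\le2$, $D^\alpha G'$ differs from $U_{q_0}D^\alpha G_0U_{q_0}^*$ by at most $CKt$ in norm. The latter differs from $D^\alpha G_0$ by at most $Ct$, because $\|[h_{q_0},D^\alpha G_0]\|\le C\eps$. Thus
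\[
\|g-F(v^2+W)\|_{C^2}\le C(KT_0+\eps).
\]
For small $KT_0$, this has the following consequences.
\begin{itemize}
\item[(a)] We have $g\ge\mu+3/4$ wherever $v^2+W(x)\ge\mu+1$.
\item[(b)] If $W(x)\le\mu+1$, then $\nabla_v^2g\ge1$ on the ball $\mathcal B_x=\{v:v^2+W(x)\le\mu+2\}$. The function $g(x,\cdot)$ has a unique minimizer $v_*(x)$, close to zero, and $|\nabla_vg|\ge|v-v_*(x)|$ on $\mathcal B_x$.
\item[(c)] For $|\nu-\mu|\le c_0$, let $d_\nu(x)=\min\{1,|\inf_vg(x,v)-\nu|\}$. Then $|\{x:d_\nu(x)\le s\}|\le Cs$ for small $s$. This holds because $g(x,v_*(x))$ is $C^1$-close to $W$, and $\nabla W\ne0$ near the level $\mu$.
\end{itemize}
The main estimate of this section is the next lemma, whose proof we postpone.

\begin{lemma}\label{lm:shell}
For $|\nu-\mu|\le c_0$, the projection $P=\one(|H_t-\nu|\le\eps)$ satisfies
\[
P(x;x)\le CN\eps\,\log^2\frac2{\max\{\eps^{1/3},d_\nu(x)\}} .
\]
\end{lemma}

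By (\ref{eq:weyl}), $\tr\,P\le CN\eps$. Together with (c), the lemma therefore gives
\begin{equation}\label{eq:Pr}
\|\rho_P\|_{L^r}\le C_rN\eps\quad(r<\infty),\qquad\|\rho_P\|_{L^\infty}\le CN\eps|\log\eps|^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:dens}]
We first dominate the commutators by a function of $H_t$. Write
\[
[z_j,\tom_t]=(1-\tom_t)z_j\tom_t-\tom_tz_j(1-\tom_t),\qquad[z_j,G]=\eps D_jG'+\eps D_j(G-G').
\]
We apply (\ref{eq:syl}) once, and then once more to the term with $D_jG'$. By (\ref{eq:Greg}) and (\ref{eq:Gdiff}), we obtain, for $\eps\le u\le1$,
\[
\|\one(|H_t-\mu_N|>u)[z_j,\tom_t]\|\le C\frac\eps u\Big(\frac\eps u+\eps^{3/8}\Big)\le C\Big(\frac\eps u\Big)^{11/8}.
\]
We also have $\|\langle H_t\rangle^{16}[z_j,\tom_t]\|\le C$. Interpolation with the case $u=1$ gives
\[
\|\langle H_t\rangle^4\one(|H_t-\mu_N|>1)[z_j,\tom_t]\|\le C\eps .
\]
Define
\[
\Psi(\lambda)=\Big\langle\frac{\lambda-\mu_N}\eps\Big\rangle^{-5/4}\one(|\lambda-\mu_N|\le1)+\eps\langle\lambda\rangle^{-4}.
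\]
Summing over dyadic $u$, we find $\|\Psi(H_t)^{-1}[z_j,\tom_t]\|\le C$. By (\ref{eq:diff}), the same holds with $\omega_{N,t}$ in place of $\tom_t$. Hence $|[z_j,\omega_{N,t}]|^2\le C\Psi(H_t)^2$. Since the square root is operator monotone,
\[
|[z_j,\omega_{N,t}]|\le C\Psi(H_t)\le C\sum_{|n|\eps\le c_0/2}\langle n\rangle^{-5/4}\,\one(|H_t-\mu_N-n\eps|\le\eps)+C\eps\Lambda^{-4}.
\]
By (\ref{eq:Pr}) and (\ref{eq:diag}), this proves the bounds of the theorem on $[0;t_1]$.

It remains to show that (\ref{eq:boot}) improves. We have $|\partial_i\rho_t|\le(N\eps)^{-1}\rho_{|[p_i,\omega_{N,t}]|}\le C|\log\eps|^2$. Therefore
\begin{equation}\label{eq:high}
\|\rho^q\|_{L^\infty}\le C|\log\eps|^2q^{-1}.
\end{equation}

For low frequencies, we compare with the classical density
\[
\varrho(x)=(2\pi)^{-3}\,|\{v:g(x,v)\le\mu_N\}| .
\]
Let $n$ be the lower symbol of $\tom_t$. From $\|\cT G-g\cT\|\le C\sqrt\eps$ we get $\|(G-g(\zeta))e_\zeta\|\le C\sqrt\eps$. By Chebyshev's inequality,
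\[
|n-\one(g\le\mu_N)|\le\min\big\{1,C\eps(g-\mu_N)^{-2}\big\}.
\]
Also, $n\le C\langle v\rangle^{-8}$ by (\ref{eq:mom}). By (a) and (b), $|\{v:|g(x,v)-\mu_N|\le s\}|\le Cs$ for $s\le1/4$. Integrating over $v$, we obtain
\[
\Big|(2\pi)^{-3}\int n(x,v)\,dv-\varrho(x)\Big|\le C\sqrt\eps .
\]
The first term is the convolution of $\trho_t$ with a Gaussian of width $\sqrt\eps$. On frequencies $q\le\eps^{-1/2}$, this convolution has an inverse bounded on $L^\infty$. With (\ref{eq:rho}), we conclude that
\begin{equation}\label{eq:low0}
\|\rho^q\|_{L^\infty}\le C\|\varrho^q\|_{L^\infty}+C\sqrt\eps\qquad(2\le q\le q_0).
\end{equation}

We claim that
\begin{equation}\label{eq:second}
|\varrho(x+y)+\varrho(x-y)-2\varrho(x)|\le C|y|^{3/2}.
\end{equation}
We may assume that $s=|y|$ is small and, by (a), that $W(x)\le\mu+1$. If $\mu_N-g(x,v_*(x))\le C_1s$, all three terms are $O(s^{3/2})$ by (b). Otherwise, with $C_1$ large, we use polar coordinates around $v_*(x)$. On each ray, $g(x,\cdot)$ crosses the level $\mu_N$ at a radius $r_0\gg\sqrt s$, with slope $g'\simeq r_0$. The function $g(x\pm y,\cdot)$ can cross this level only where $|r-r_0|\le Cs/r_0$. In that range, Taylor's formula gives
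\[
g(x\pm y,r)=\mu_N+g'(r-r_0)\pm y\cdot\nabla_xg(x,r_0)+O(s^2/r_0^2).
\]
So the crossings occur at $r_\pm=r_0\mp y\cdot\nabla_xg/g'+O(s^2/r_0^3)$. It follows that $r_+^3+r_-^3-2r_0^3=O(s^2/r_0)=O(s^{3/2})$. Integration over the rays proves (\ref{eq:second}).

The kernel defining $\varrho^q$ is even and has zero mean. So (\ref{eq:second}) gives $\|\varrho^q\|_{L^\infty}\le Cq^{-3/2}$. Since $\sqrt\eps\le q_0^{-5/4}$, (\ref{eq:low0}) becomes
\begin{equation}\label{eq:low}
\|\rho^q\|_{L^\infty}\le C_2\,q^{-5/4}\qquad(2\le q\le q_0),
\end{equation}
with $C_2\geq1$ independent of $K$. We choose $K=2C_2$, and then $T_0$. For large $N$, (\ref{eq:high}) and (\ref{eq:low}) show that (\ref{eq:boot}) holds strictly at $t=0$, and that it holds strictly on any interval $[0;t_1]\subset[0;T_0]$ on which it holds. For fixed $N$, the norms in (\ref{eq:boot}) are continuous in $t$. Hence we can take $t_1=T_0$.
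\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:shell}]
Fix $x_0$. Since $P(x_0;x_0)=\|P\delta_{x_0}\|^2$ and $N\eps=\eps^{-2}$, we have to bound $\|P\delta_{x_0}\|$ by $C\eps^{-1}$ times a logarithm. Put $d=d_\nu(x_0)$ and $\kappa_0=\max\{\eps^{1/3},cd\}$, with $c$ small. Let $v_*=v_*(x_0)$ if $W(x_0)\le\mu+1$, and $v_*=0$ otherwise. We choose a smooth partition of unity in the velocity,
\[
1=\ph_{\rm in}+\sum_l\ph_l+\ph_{\rm out},
\]
with the following properties.
\begin{itemize}
\item The function $\ph_{\rm in}$ is supported in $|v-v_*|\le2\kappa_0$, and $|\nabla\ph_{\rm in}|\le C/\kappa_0$.
\item The function $\ph_{\rm out}$ is fixed and supported in $|v|\ge R_0$. The constant $R_0$ is so large that $g\ge\mu+3/4$ for $|v|\ge R_0-1$.
\item Each $\ph_l$ is supported in a ball of radius $c\kappa_l$, and $|\nabla\ph_l|\le C/\kappa_l$. Here $\kappa_l\in[\kappa_0;1]$ is the minimum of one and the distance from $v_*$ to the center of the ball. There are at most $C\log(2/\kappa_0)$ indices $l$.
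\end{itemize}
It is enough to show that $\|P\ph(p)\delta_{x_0}\|\le C/\eps$ for each function $\ph$ of the partition.

We begin with $\ph_{\rm out}$. Let $\psi=\ph_{\rm out}(p)\psi'$, with a normalized $\psi'$ in the range of $P$. By (\ref{eq:Greg}), $\|(G-\nu)\psi\|\le C\eps$. The mass of $\cT\psi$ in $|v|\le R_0-1$ is at most $C\eps\|\psi\|^2$. So (\ref{eq:inter}) gives $\langle\psi,(G-\nu)\psi\rangle\ge\frac12\|\psi\|^2$, and hence $\|\psi\|\le C\eps$. Since $\|m^{-2}\psi\|\le C$, we get $\|m^{-1}\psi\|\le C\sqrt\eps$. Therefore $|\psi(x_0)|\le C\eps^{-3/2}\|m^{-1}\psi\|\le C/\eps$, as required.

For any other function $\ph$ of the partition, with scale $\kappa\geq\eps^{1/3}$, the vector $\psi=\ph(p)\delta_{x_0}$ satisfies
\begin{equation}\label{eq:cell}
\|\psi\|\le C(\kappa/\eps)^{3/2},\qquad\|(x-x_0)\psi\|\le C\frac\eps\kappa(\kappa/\eps)^{3/2}.
\end{equation}
We need an elliptic estimate for such vectors. Let $B$ be bounded and self-adjoint, and let $b$ be real, with $|\nabla b|\le C$ and $\|\cT B-b\cT\|\le C\sqrt\eps$. Let $I$ be an interval such that $\mathrm{dist}(b(x_0,v),I)\ge\theta$ on the support of $\ph$. Then
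\begin{equation}\label{eq:ell}
\|\one(B\in I)\psi\|\le C\frac{\sqrt\eps}\theta(\kappa/\eps)^{3/2}.
\end{equation}
To see this, let $\Sigma=\{\zeta:\mathrm{dist}(b(\zeta),I)\ge\theta/2\}$. Applying (\ref{eq:syl}) on each side of $I$, we get $\|\one_\Sigma\cT\one(B\in I)\|\le C\sqrt\eps/\theta$. The complement of $\Sigma$ is at distance at least $\theta/C$ from $\{x_0\}\times\mathrm{supp}\,\ph$. The two marginals of $|\cT\psi|^2$ are the position and momentum distributions of $\psi$, smoothed at the scale $\sqrt\eps$. So Chebyshev's inequality, (\ref{eq:cell}) and $\eps/\kappa\le\sqrt\eps$ bound $\|\one_{\Sigma^c}\cT\psi\|$ by the right side of (\ref{eq:ell}). This proves (\ref{eq:ell}).

Consider $\ph_{\rm in}$. If $\kappa_0=\eps^{1/3}$, then $\|\psi\|\le C/\eps$. Otherwise $|g(x_0,v)-\nu|\ge d/2$ on its support, and (\ref{eq:ell}) with $B=G$ gives $\|P\psi\|\le C\sqrt d/\eps$.

Consider finally $\ph_l$, and write $\kappa=\kappa_l$. If $g(x_0,\cdot)\ge\mu+3/4$ on its support, (\ref{eq:ell}) again gives $\|P\psi\|\le C/\eps$. If not, then by (a), and since $c$ is small, the support lies in $\mathcal B_{x_0}$. By (b) there is then a unit vector $e$ with $e\cdot\nabla_vg(x_0,\cdot)\ge\kappa/2$ on the support. We apply Lemma \ref{lm:pos}, with $n=1$ and
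\[
A=e\cdot(x-x_0),\qquad B=\frac i\eps[G',A],\qquad B'=\frac i\eps[G-G',A],\qquad Y=\kappa^{-1}y(B/\kappa).
\]
Here $y$ is smooth, $y(s)=1/s$ for $s\ge1/4$, $y(s)=0$ for $s\le1/8$, and $0\le sy(s)\le1$.

Let us check the assumptions. By (\ref{eq:Greg}), $\|[G,B]\|+\|[A,B]\|\le C\eps$. Since $y'$ has an integrable Fourier transform, this gives the required bounds on the commutators of $Y$. By (\ref{eq:Gdiff}), $\|B'\|\le\eps^{3/8}\le\kappa|\log\eps|^{-2}$ for large $N$.

The lower symbol of $B$ is $e\cdot\nabla_vg$. So (\ref{eq:inter}) and (\ref{eq:ell}), with $I=(-\infty;\kappa/4]$, give
\[
\|(1-BY)\psi\|^2\le\|\one(B\le\kappa/4)\psi\|^2\le C\kappa\eps^{-2}.
\]
Lemma \ref{lm:pos} and (\ref{eq:cell}) now yield
\[
\|P\psi\|^2\le\frac C{\kappa^2}\,\frac\eps\kappa\Big(\frac\kappa\eps\Big)^3+C\kappa\eps^{-2}\le C\eps^{-2}.
\]
Summing over the partition completes the proof.
\end{proof}

\begin{thebibliography}{99}

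\bibitem{BC} H.~Bahouri, J.-Y.~Chemin. \'Equations de transport relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides. \emph{Arch. Rational Mech. Anal.} 127 (1994).

\bibitem{BPS} N.~Benedikter, M.~Porta, B.~Schlein. Mean-field evolution of fermionic systems. \emph{Comm. Math. Phys.} 331 (2014).

\bibitem{BeC} A.~Bertozzi, P.~Constantin. Global regularity for vortex patches. \emph{Comm. Math. Phys.} 152 (1993).

\bibitem{BDF} A.~Bove, G.~Da Prato, G.~Fano. On the Hartree-Fock time-dependent problem. \emph{Comm. Math. Phys.} 49 (1976).

\bibitem{CL} E.~C\'ardenas, L.~Lafleche. Commutator estimates and quantitative local Weyl's law for Schr\"odinger operators with non-smooth potentials. Preprint (2025).

\bibitem{CLLS} J.~J.~Chong, L.~Lafleche, J.~Lee, C.~Saffirio. Commutator estimates for low-temperature Fermi gases. arXiv:2604.02297.

\bibitem{CLS} J.~J.~Chong, L.~Lafleche, C.~Saffirio. From many-body quantum dynamics to the Hartree-Fock and Vlasov equations with singular potentials. \emph{J. Eur. Math. Soc.} 26 (2024); arXiv:2103.10946.

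\bibitem{CLS2} J.~J.~Chong, L.~Lafleche, C.~Saffirio. Global-in-time semiclassical regularity for the Hartree-Fock equation. \emph{J. Math. Phys.} 63 (2022).

\bibitem{DS} M.~Dimassi, J.~Sj\"ostrand. \emph{Spectral Asymptotics in the Semi-Classical Limit}. Cambridge University Press, 1999.

\bibitem{DL} R.~J.~DiPerna, P.-L.~Lions. Global weak solutions of Vlasov-Maxwell systems. \emph{Comm. Pure Appl. Math.} 42 (1989).

\bibitem{FM} S.~Fournais, S.~Mikkelsen. An optimal semiclassical bound on commutators of spectral projections with position and momentum operators. \emph{Lett. Math. Phys.} 110 (2020).

\bibitem{K} T.~Kato. Smooth operators and commutators. \emph{Studia Math.} 31 (1968).

\bibitem{La} L.~Lafleche. Optimal semiclassical regularity of projection operators and strong Weyl law. \emph{J. Math. Phys.} 65 (2024).

\bibitem{LaP} D.~Lazarovici, P.~Pickl. A mean field limit for the Vlasov-Poisson system. \emph{Arch. Rational Mech. Anal.} 225 (2017).

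\bibitem{LP} P.-L.~Lions, T.~Paul. Sur les mesures de Wigner. \emph{Rev. Mat. Iberoamericana} 9 (1993).

\bibitem{LPe} P.-L.~Lions, B.~Perthame. Propagation of moments and regularity for the 3-dimensional Vlasov-Poisson system. \emph{Invent. Math.} 105 (1991).

\bibitem{Lo} G.~Loeper. Uniqueness of the solution to the Vlasov-Poisson system with bounded density. \emph{J. Math. Pures Appl.} 86 (2006).

\bibitem{Pe} V.~V.~Peller. \emph{Hankel Operators and Their Applications}. Springer, 2003.

\bibitem{PRSS} M.~Porta, S.~Rademacher, C.~Saffirio, B.~Schlein. Mean field evolution of fermions with Coulomb interaction. \emph{J. Stat. Phys.} 166 (2017); arXiv:1608.05268.

\end{thebibliography}

\end{document}
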